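\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\esc}{\mathscr{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ar}[1]{\lvert #1\rvert_\infty}
\newcommand{\half}{\tfrac12}

\title{Degeneration to infinite slope on the Coleman-Mazur eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Coleman and Mazur asked whether an analytic family of finite-slope eigenforms can converge to an eigenform of infinite slope. Over a punctured disc it cannot, because the eigencurve is proper. We show that it can once we remove from the punctured disc a sequence of open discs whose radii are vanishingly small compared with their distance from the puncture. Such families exist for every $p\ge11$ and every tame level $\Gamma_0(N)$, and the limit can be a classical form. The same geometry shows that the eigencurve has only finitely many irreducible components over any disc, however small, that contains a $\Q_p$-rational weight. Neither result has a hypothesis on the residual representation.
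\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $p\nmid N$, and let $\esc$ be the cuspidal $p$-adic eigencurve of tame level $\Gamma_0(N)$ (\cite{CM}, \cite{Buz}). Its points are the normalized overconvergent cuspidal eigenforms with $a_p\neq0$. Coleman and Mazur asked whether a family of such forms over a punctured disc can tend to a form with $a_p=0$. After partial results in \cite{BC} and \cite{Cal}, Diao and Liu \cite{DL} showed that it cannot. This is called the properness of the eigencurve. Ye \cite{Ye} revisited their theorem by modular methods.

Properness leaves open whether finite slope can degenerate to infinite slope along a connected analytic family of some other shape. Coleman and Stein \cite{CS} found \emph{sequences} of finite-slope forms with an infinite-slope limit, but their construction does not join the terms by a convergent family. We show that degenerating families exist, over a base that is very nearly a punctured disc. Write $D^\times$ for the punctured closed unit disc over $\mathbb{C}_p$, and normalize the valuation by $v(p)=1$.

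\begin{thm}\label{thm:main}
Let $p\ge11$. There is a constant $C_0$, depending only on $p$, with the following property. Let $f$ be a newform of weight $k\ge2$ and level $Np$ whose nebentypus has conductor $p$, and suppose that
\[
C_0\log k\le v(a_p(f))\le k-1-C_0\log k.
\]
Then there are disjoint open discs $D_j=\{|t-t_j|<r_j\}\subset D^\times$ with
\[
t_j\to0,\qquad r_j/|t_j|=O\bigl(v(t_j)^{-1/2}\bigr),
\]
and an analytic map $t\mapsto f_t$ from $D^\times\setminus\bigcup_jD_j$ to $\esc$, such that as $t\to0$ the weight of $f_t$ tends to that of $f$ and
\[
f_t(q)\longrightarrow\sum_{p\nmid n}a_n(f)q^n
\]
uniformly in the coefficients. The limit is a classical eigenform of infinite slope.
\end{thm}

The base is connected, and it contains the whole Berkovich segment from the Gauss point to the puncture. The slope condition holds for all but $O(\log k)$ of the newforms of given weight, level and character (Section~\ref{sec:chain}), so there are infinitely many such $f$ for every $N$. By properness, the family cannot be extended over all but finitely many of the $D_j$.

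Coleman and Mazur also asked whether the eigencurve has finitely many irreducible components. Liu, Truong, Xiao and Zhao \cite{LTXZ2} proved this for the part attached to an irreducible residual representation that is reducible and very generic at $p$. One might expect a component to fall into infinitely many pieces over a small region of weight space, as happens near the boundary \cite{LWX}. Around a $\Q_p$-rational weight, this never happens.

\begin{thm}\label{thm:comp}
Let $p\ge11$, and let $\Omega$ be any closed disc in weight space that contains a $\Q_p$-rational weight, for example an integer weight. Then the part of $\esc$ lying over $\Omega$ has finitely many irreducible components.
\end{thm}

The bound $p\ge11$ is that of \cite{LTXZ2}. We do not treat forms $f$ of trivial nebentypus in Theorem~\ref{thm:main}, or the question of properness in higher dimension raised in \cite{Ye}.

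\subsection{Method of proof}

Our main input is the ghost conjecture of Bergdall and Pollack \cite{BP}, in the cases proved in \cite{LTXZ1} and \cite{LTXZ2}. We apply it only to an auxiliary sequence of CM residual representations of varying tame level. Their eigencurves all have the same slopes, but the leading terms of their $U_p$-eigenvalues run through infinitely many residue classes.

Outside special weights, the weight and the $U_p$-eigenvalue determine the Galois representation at $p$. So the spectral curve of $\esc$ must avoid almost all of the auxiliary ones. It follows that the slope on $\esc$ cannot cross an auxiliary slope. We call such a barrier a \emph{wall}. It is an instance of the fact that non-constant reduction prevents a family of $(\varphi,\Gamma)$-modules from coming from Galois representations (compare \cite{Hel}).

Between two walls lies a \emph{sheet} of $\esc$, of bounded degree over a disc with many small holes. As the weight enters a hole around an integer $k$, two sheets of slopes $\sigma$ and $k-2-\sigma$ move toward slope $(k-2)/2$. For ghost slopes this motion was studied by An \cite{An}. We show that the two sheets are joined by a \emph{neck}, which is a finite cover of a long annulus in the $a_p$-line. To see the neck we blow up the $p$-new points, as in the trianguline parameter space of Colmez and Chenevier (\cite{Colmez}, \cite{Che}; see also \cite{CGY}).

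A component containing one sheet of large slope is led through necks to a positive proportion of all sheets. This gives Theorem~\ref{thm:comp}. For Theorem~\ref{thm:main} we follow an infinite chain of sheets and necks. Hecke eigenvalues converge along it because bounded functions are nearly constant on long annuli and away from small holes. We identify the limit using the two $p$-stabilizations of an oldform, as Coleman and Stein do.

\subsection{Organization}

Section~\ref{sec:walls} constructs walls, sheets and necks. Sections~\ref{sec:ghost} and~\ref{sec:isolated} concern the ghost series. Section~\ref{sec:crit} gives a criterion for a wall, Section~\ref{sec:blowup} treats the blow-up, and Section~\ref{sec:sheets} collects the consequences for $\esc$. In Section~\ref{sec:apps} we first prove Theorem~\ref{thm:comp} and then Theorem~\ref{thm:main}.

\section{Walls, sheets and necks}\label{sec:walls}

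We work with Berkovich spaces over $\mathbb{C}_p$. We write $|\cdot|$ for the $p$-adic absolute value and $\ar{\cdot}$ for the real one.

Fix an even component $W$ of weight space, say the one containing the integers $k\equiv k_0\pmod{p-1}$. It is an open unit disc with coordinate $w(\kappa)=\kappa(\exp p)\exp(-2p)-1$. Let $E$ be the normalization of $\esc$ over $W$. It is a smooth curve without boundary, and the functions $a_n$ on it are bounded by $1$. Put $\lambda=a_p$. The map $(w,\lambda):E\to W\times\Gm$ is finite, and $w$ is nonconstant on every component.

\subsection{The ghost series}\label{sec:ghost}

Choose $b$ with $2b+4\equiv k_0$ and $b\not\equiv0,-3\pmod{p-1}$. One of the two solutions of the first congruence will do.

Take a CM newform of weight $4$, trivial character and level prime to $p$, with $p$ split in the CM field. Twist its Hecke character by the finite order characters of the anticyclotomic $\Z_\ell$-extension, for some $\ell\ne p$. The primes above $p$ are finitely decomposed in this extension. We therefore get newforms $\vartheta_1,\vartheta_2,\dots$ of weight $4$ and levels $\Gamma_0(N_\alpha)$, ordinary at $p$, whose unit roots have distinct reductions $\beta_\alpha\in\overline{\mathbb{F}}_p^\times$.

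Let $\bar\rho_\alpha$ be the residual representation of $\vartheta_\alpha$ twisted by $\omega^b$, where $\omega$ is the mod $p$ cyclotomic character. Its restriction to inertia at $p$ is $\omega^{b+3}\oplus\omega^b$. It is absolutely irreducible, and it is very generic in the sense of \cite{LTXZ2}, with $a=2$. The semisimplifications at $p$ of the $\bar\rho_\alpha$ are pairwise nonisomorphic. Let $E_\alpha$ be the $\bar\rho_\alpha$-part of the normalized eigencurve of tame level $\Gamma_0(N_\alpha)$.

By the dimension formulas of \cite[\S4]{LTXZ1}, the ghost series for the pair $(2,b)$ has the following form. The integer weights $k\ge2$ in $W$ are indexed as $k(M)=k_*+(p-1)M$ for a suitable $k_*$. There is a nondecreasing function $d(M)$, with $0\le d(M)\le M$ and $d(M+p+1)=d(M)+2$, which takes every positive integer value at least four times. (In the notation of that paper, $d^{\rm Iw}=2M$ and $d^{\rm ur}=d(M)$.) With $w_M=w(k(M))$, put
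\[
m_n(M)=\max\bigl(0,\,M-d(M)-\ar{n-M}\bigr),\qquad g_n=\prod_M(w-w_M)^{m_n(M)}.
\]
The \emph{ghost slopes} at $w$ are the Newton slopes of $\sum_{n\ge0}g_n(w)X^n$.

\begin{thm}[Liu-Truong-Xiao-Zhao]\label{thm:ghost}
For each $\alpha$ there is an integer $\mathsf{m}_\alpha\ge1$ such that the following hold.
\begin{enumerate}
\item At every $w\in W(\mathbb{C}_p)$, the positive slopes of $U_p$ on the $\bar\rho_\alpha$-part of the overconvergent forms are the positive ghost slopes, each repeated $\mathsf{m}_\alpha$ times.
\item For large $M$, the $p$-new subspace of $S_{k(M)}(\Gamma_0(N_\alpha p))_{\bar\rho_\alpha}$ has dimension $2\mathsf{m}_\alpha(M-d(M))$.
\item Let $\hat g_n=g_n/(w-w_M)^{m_n(M)}$. For $0\le\ell\le M-d(M)$,
\[
v(\hat g_{M+\ell}(w_M))-v(\hat g_{M-\ell}(w_M))=(k(M)-2)\ell.
\]
\item For $1\le j\le d(M)$, the $j$-th and $(2M+1-j)$-th ghost slopes at $w_M$ add up to $k(M)-1$.
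\end{enumerate}
\end{thm}

Part 1 is \cite[Theorem 1.3]{LTXZ2}. Parts 3 and 4 are in \cite[Proposition 4.18]{LTXZ1}. Part 2 follows from Part 1 and the bound $\lfloor\frac{k-1}{p+1}\rfloor$ on old slopes proved in those papers: exactly $2(M-d(M))$ ghost slopes equal $(k-2)/2$, and no oldform has this slope.

On the disc $v(w)\ge1$ we use the coordinate $z$ given by
\[
w=\exp\bigl(p(k_*-2+(p-1)z)\bigr)-1.
\]
Then $v(w-w_M)=1+v(z-M)$, and the $\Q_p$-rational weights are the points $z\in\Z_p$.

Let $I_n=\{M:d(M)<n\le2M-d(M)\}$. This is an interval of integers with endpoints $\frac{p+1}{2p}n+O(1)$ and $\frac{p+1}2n+O(1)$. Put
\begin{equation}\label{eq:R}
R_n=\frac{g_n}{g_{n-1}}=\prod_{M\in I_n,\,M\ge n}(w-w_M)\prod_{M\in I_n,\,M<n}(w-w_M)^{-1},
\end{equation}
and $\sigma_n(w)=v(R_n(w))$. The periodicity of $d$ gives $\deg R_{n+2p}=\deg R_n+(p-1)^2$ for large $n$.

\subsection{Isolated ghost slopes}\label{sec:isolated}

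Write $v(w-w_M)=\gamma+x_M$, where $\gamma=\min(1,v(w))$. Thus $x_M=0$ if $\gamma<1$, and $x_M=v(z-M)$ otherwise. Define
\[
U_n=\bigl\{w\in W:\ x_M<\half\ar{M-n+\half}\text{ for all }M\in I_n\bigr\}.
\]
This is the complement of finitely many closed discs in $W$, so it is connected. The function $R_n$ is a unit on it.

\begin{lem}\label{lem:isolated}
For $w\in U_n$, the $n$-th ghost slope is $\sigma_n(w)$, and every other ghost slope differs from it by at least $\frac45\gamma$. If the inequality defining $U_n$ holds for all integers $M$, then
\[
\frac{\sigma_j(w)-\sigma_n(w)}{j-n}\ge\frac45\gamma\qquad(j\ne n).
\]
\end{lem}

\begin{proof}
For the first assertion put $x'_M=x_M$ if $M\in I_n$ and $x'_M=0$ otherwise. For the second put $x'_M=x_M$. Let $y'_j=\sum_Mm_j(M)(\gamma+x'_M)$. Then $y'_j\le v(g_j(w))$, with equality for $j=n-1$ and $j=n$.

As a function of $j$, the second difference of $m_j(M)$ consists of $+1$ at $d(M)$, $-2$ at $M$, and $+1$ at $2M-d(M)$. Since $d$ takes each positive value at least four times,
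\[
y'_{j+1}-2y'_j+y'_{j-1}\ge2\gamma-2x'_j.
\]
Over any interval of $\ell$ integers we have
\begin{equation}\label{eq:sum}
\sum x_M\le\max x_M+\frac{\ell-1}{p-1},
\end{equation}
because $x_M\le v(M-M_1)$ if the maximum is attained at $M_1$. The same argument applies to any subset of the interval. So the sum of $x'_j$ over $n\le j<n+\ell$, or over $n-\ell\le j<n$, is at most $\ell/2+\ell/10$. The second differences over either range therefore sum to at least $\frac45\gamma\ell$. Both assertions follow.
\end{proof}

\begin{defn}
An element $\theta\in\Z_p$ is \emph{regular} if $v(\theta-r)<\half\ar r$ for all $r\in\half+\Z$. A pair of integers $(n,M)$ with $1.2n\le M\le2n$ is \emph{good} if $\theta=M-n+\half$ satisfies this inequality for all $r\ne\theta$. Equivalently,
\[
v(M-M')<\half\ar{M'-n+\half}\quad\text{for all integers }M'\ne M.
\]
\end{defn}

The last condition is unchanged if $n$ is replaced by its \emph{reflection}
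\[
n^*=2M+1-n=n+2\theta.
\]

\begin{lem}\label{lem:good}
Fix $\mu\ge1$ and $\theta_0\in\{0,1\}$. For large $n$, consider the integers $M\in[1.5n,1.9n]$ with $M-n+\half\equiv\theta_0\pmod{p^\mu}$. The pair $(n,M)$ is good for at least $5/6$ of them.
\end{lem}

\begin{proof}
We have $v(\theta_0-r)\le\log_p(2\ar r+2)$, and $v(\theta_0-r)=0$ unless $\ar r\ge p/2-1$. So $\theta_0$ is regular.

Suppose the inequality for $\theta$ fails at some $r\ne\theta$. Then $\ar r=O(\log n)$. Also $r\equiv\theta_0\pmod{p^\mu}$, since otherwise $v(\theta-r)=v(\theta_0-r)$. In particular $\ar r\ge p^\mu/2-1$. Each such $r$ rules out a proportion at most $p^{\mu-\ar r/2}+O(1/n)$ of the $M$. The total is at most $3p^{\mu+1/2-p^\mu/4}+o(1)$, which is less than $1/6$.
\end{proof}

\subsection{A criterion for walls}\label{sec:crit}

Let $W_{\Z_p}$ be the set of weights whose derivative at $1$ lies in $\Z_p$. It meets each closed subdisc of $W$ in a compact set of $\mathbb{C}_p$-points.

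\begin{lem}\label{lem:galois}
Suppose a point of $E$ and a point of $E_\alpha$ have the same image $(w,\lambda)$, with $w\notin W_{\Z_p}$ and $v(\lambda)>0$. Then their residual representations have the same semisimplification at $p$.
\end{lem}

\begin{proof}
The spectral curves of the two residual representations are defined over a finite extension of $\Q_p$. Algebraic points are dense in their intersection, so we may assume that both points are algebraic.

Let $V$ be the dual of the Galois representation at either point, restricted to a decomposition group at $p$. By \cite[Theorem 6.3]{Kis}, $D_{\rm cris}(V)^{\varphi=\lambda}\ne0$. One Sen weight of $V$ is $0$ and the other is not an integer. So the $(\varphi,\Gamma)$-module of $V$ is an extension of $\mathcal{R}(\delta_2)$ by $\mathcal{R}(\delta_1)$, where $\delta_1$ is unramified with $\delta_1(p)=\lambda$, and $\delta_1\delta_2$ is determined by $w$. The extension is nonsplit, since it is \'etale and $v(\lambda)>0$. The space of such extensions has dimension one by \cite[Th\'eor\`eme 0.2]{Colmez}. Hence $(w,\lambda)$ determines $V$.
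\end{proof}

We use two kinds of \emph{charts} on the $(w,\lambda)$-plane. Each is an open set $\cV\subset B\times\Gm$ containing $B\times\{|u|=1\}$, where $B$ is a connected open subset of the line and $u$ is the coordinate on $\Gm$. The first kind is the \emph{$n$-th chart}, for $n\ge2$:
\[
B=U_n,\qquad u=\lambda/R_n(w),\qquad\cV=B\times\Gm.
\]
The second is defined in Section~\ref{sec:blowup}. In both, $v(\lambda)>0$ where $|u|=1$, and the part $E_\cV$ of $E$ with coordinates in $\cV$ is finite over $\cV$. The same is true of each $E_\alpha$. We will use repeatedly that a closed analytic subset of $B\times\Gm$ on which $u^{\pm1}$ are bounded, locally on $B$, is finite over $B$.

We say that a chart is a \emph{wall} for $E$ if $\{|u|=1\}$ is open and closed in $E_\cV$. Then so are $\{|u|<1\}$ and $\{|u|>1\}$.

Suppose $|u|=1$ on a connected component of $(E_\alpha)_\cV$. That component is finite and surjective over $B$. A nonconstant function on a connected smooth curve without boundary is an open map. So $u$ takes values in a single residue class on the component.

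\begin{defn}
A chart is \emph{rich} if for every $\alpha$ there is a connected component $Z_\alpha$ of $(E_\alpha)_\cV$ on which $|u|=1$, and the residue classes $c_\alpha$ of $u$ on the $Z_\alpha$ are pairwise distinct.
\end{defn}

\begin{prop}\label{prop:wall}
A rich chart is a wall for $E$.
\end{prop}

\begin{proof}
A connected subset of the line that misses the Gauss point and meets a residue disc lies in that disc. So it suffices to show that $u$ sends no point $\eta\in E_\cV$ to the Gauss point.

Suppose it does. Then $\eta$ is of type $2$. For all but finitely many $c\in\overline{\mathbb{F}}_p^\times$, there is an open disc $\Delta_c\subset E_\cV$ with boundary $\eta$ which $u$ maps onto the residue disc of $c$. The set $W_{\Z_p}$ meets only finitely many directions at $w(\eta)$. Hence for all but finitely many $c$, the image $w(\Delta_c)$ misses $W_{\Z_p}$.

Choose $\alpha$ so that $c=c_\alpha$ has both properties, and so that $\bar\rho_\alpha$ and the residual representation on $\Delta_c$ have different semisimplifications at $p$. Let $\tilde c$ lift $c$. The image of $\Delta_c$ in $B$ is relatively compact. So there is $\varrho<1$ with $|u-\tilde c|\le\varrho$ on the part of $Z_\alpha$ above this image.

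Let $P(X)\in\mathcal{O}(B)[X]$ be the characteristic polynomial of $u$ for the finite flat map $Z_\alpha\to B$. On $\Delta_c$ we have $|P(u)|=|u-\tilde c|^{\deg P}$ wherever $|u-\tilde c|>\varrho$. Thus $P(u)$ has nonconstant absolute value on the disc $\Delta_c$, and so it has a zero there. This zero has the same image $(w,\lambda)$ as a point of $Z_\alpha$, contradicting Lemma~\ref{lem:galois}.
\end{proof}

By Theorem~\ref{thm:ghost}(1) and Lemma~\ref{lem:isolated}, the $n$-th chart is a wall for each $E_\alpha$.

\begin{lem}\label{lem:seed}
Fix a character $\chi_1$ of order $p$ and conductor $p^2$, and put $\chi=\omega^b\chi_1$, where $\omega$ now denotes the Teichm\"uller character. For each large $k\equiv b+4\pmod{p-1}$ there is an index $n(k)$ such that $\sigma_{n(k)}=k-1$ at the weight $(k,\chi)$, and the $n(k)$-th chart is rich. Moreover $n(k+p-1)=n(k)+2p$.
\end{lem}

\begin{proof}
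The Hida family through $\vartheta_\alpha$ contains a form $g$ of weight $k$ and nebentypus $\chi^{-1}$, and $a_p(g)$ reduces to $\beta_\alpha$. The newform attached to $g\otimes\chi$ has nebentypus $\chi$ and $U_p$-eigenvalue $p^{k-1}/a_p(g)$. It gives a point of $E_\alpha$ of weight $(k,\chi)$.

At this weight $v(w)=1/(p-1)$, so $w$ lies in every $U_n$ and the ghost slopes are the numbers $\deg R_n/(p-1)$. Hence $k-1=\deg R_n/(p-1)$ for a unique $n=n(k)$. At our point, $\lambda/R_n$ reduces to $\beta_\alpha^{-1}$ times a constant independent of $\alpha$. This proves richness. The last assertion follows from the formula for $\deg R_{n+2p}$.
\end{proof}

\subsection{Blowing up the $p$-new points}\label{sec:blowup}

Let $(n,M)$ be good, with $n$ large. Put
\[
\theta=M-n+\half,\qquad d=d(M),\qquad h=\frac{k(M)-2}{2},\qquad L=\lceil\log_pM\rceil+2.
\]
Note that $d<n<n^*\le2M-d$. Let $y_j(x)$ be the valuation of $g_j$ at the Gauss point of the disc $v(z-M)\ge x$. It is nondecreasing in $x$. For $j\le2M$, the only possible zero of $g_j$ in the disc $v(z-M)\ge L$ is $M$. Therefore
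\begin{equation}\label{eq:y}
y_j(x)=y_j(L)+m_j(M)(x-L)\qquad(x\ge L,\ j\le2M).
\end{equation}
By Theorem~\ref{thm:ghost}(3), $y_j(x)-jh$ is invariant under $j\mapsto2M-j$ on $[d,2M-d]$.

Put $\varsigma_j=y_j(L)-y_{j-1}(L)$. Since $L<\theta/2$, the second part of Lemma~\ref{lem:isolated} applies to both $n$ and $n^*$ at a general point of the circle $v(z-M)=L$. Also $\varsigma_n+\varsigma_{n^*}=2h$. Hence
\[
S:=h-\varsigma_n=\varsigma_{n^*}-h\quad\text{satisfies}\quad\tfrac45\theta\le S<h.
\]

The \emph{neck chart} of $(n,M)$ has coordinates $(Y,u)$, defined by
\[
\lambda=p^hY,\qquad z-M=p^{L+S}(Y-Y^{-1})u.
\]
Write $s=v(Y)$. The base $B$ is the annulus $\ar s<S$, and $\cV$ is defined by $|z-M|<1$. The function $u$ is a map from the smooth curve $E|_{|z|\le1}$ to $\mathbb{P}^1$, so $E_\cV\to\cV$ is finite.

By \eqref{eq:R}, the functions $R_n/(z-M)$ and $R_{n^*}\cdot(z-M)$ are units on the disc $v(z-M)\ge L$. So there are constants $c^\pm$ of absolute value $1$ such that, over this disc,
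\begin{equation}\label{eq:overlap}
u\sim c^-R_n/\lambda\quad(s<0),\qquad u\sim c^+\lambda/R_{n^*}\quad(s>0).
\end{equation}
Here $\sim$ means that the ratio is congruent to $1$ modulo the maximal ideal.

\begin{prop}\label{prop:neck}
The neck chart is a wall for every $E_\alpha$. If any one of the $n$-th chart, the neck chart and the $n^*$-th chart is rich, then all three are.
\end{prop}

\begin{proof}
Consider the Gauss point of the chart with $v(Y)=s$ and $v(u)=\xi$, where
\begin{equation}\label{eq:region}
0<\ar\xi<\half,\qquad\ar s<S-\ar\xi.
\end{equation}
It maps to the Gauss point with $v(\lambda)=h+s$ and $v(z-M)=x$, where $x=L+S+\xi-\ar s>L$. The valuation of $\sum_jg_j\lambda^{-j}$ there is
\[
\phi=\min_j\bigl(y_j(x)-j(h+s)\bigr).
\]

We have $\varsigma_j<h-S$ for $j\le d$ and $\varsigma_j>h+S$ for $j>2M-d$. Moreover $y_j(x)\ge y_j(L)$, with equality at $j=d$ and $j=2M-d$. So the minimum is attained in $[d,2M-d]$. By symmetry,
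\[
\phi+Ms=\min_{d\le j\le M}\bigl(y_j(x)-jh-(M-j)\ar s\bigr).
\]
By \eqref{eq:y}, the $j$-th term exceeds the previous one by $\varsigma_j-\varsigma_n+\xi$. The minimum is therefore at $j_0=n-1$ if $\xi>0$, and at $j_0=n$ if $\xi<0$. On each half of the region \eqref{eq:region} we obtain
\[
\phi=\text{const}+(j_0-d)\xi-Ms-(M-d)\ar s.
\]

Let $F=\det(1-\lambda^{-1}U_p)$ on the $\bar\rho_\alpha$-part. The number of zero slopes does not depend on the weight, so Theorem~\ref{thm:ghost}(1) gives $v(F)=\mathsf{m}_\alpha\phi+\text{const}\cdot(h+s)$.

On the $p$-new forms of weight $k(M)$ we have $U_p^2=p^{2h}$. Let $e_\pm$ be the dimensions of the two eigenspaces, so that $e_++e_-=2\mathsf{m}_\alpha(M-d)$. At $(z,Y)=(M,\pm1)$ the operator $1-\lambda^{-1}U_p$ has corank at least $e_\pm$. So $F$ lies in the $e_\pm$-th power of the maximal ideal of that point. This ideal pulls back to $(Y\mp1)$ on the chart. Hence
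\[
\Phi=\frac F{(Y-1)^{e_+}(Y+1)^{e_-}}
\]
is analytic on $\cV$.

The denominator has valuation $\mathsf{m}_\alpha(M-d)(s-\ar s)$. The terms in $\ar s$ cancel, so $v(\Phi)$ is an affine function of $(s,\xi)$ on each half of \eqref{eq:region}. On each half a single monomial of $\Phi$ therefore dominates, and $\Phi$ has no zeros there.

No component of $(E_\alpha)_\cV$ has $Y=\pm1$ identically, since $z$ would then be constant. So $\Phi$ vanishes on $(E_\alpha)_\cV$, which thus misses the region \eqref{eq:region}. This proves the first assertion.

A component on which $|u|=1$, in any of the three charts, surjects onto the base of that chart. In the $n$-th or $n^*$-th chart it has a point with $v(z-M)=L+1$. In the neck chart it has points with $s=\pm(S-1)$. By \eqref{eq:overlap}, these points lie on $|u|=1$ in the adjacent chart too, and the two residue classes correspond under a bijection that does not depend on $\alpha$. This proves the second assertion.
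\end{proof}

\subsection{Sheets and necks of the eigencurve}\label{sec:sheets}

\begin{prop}\label{prop:count}
For all large $n$, the $n$-th chart and the neck charts of all good pairs $(n,M)$ are walls for $E$. The number $\nu_n$ of $U_p$-eigenvalues of slope at most $\sigma_n(w)$ on cuspidal overconvergent forms of tame level $\Gamma_0(N)$ does not depend on $w\in U_n$. It satisfies $\nu_n=cn+O(1)$ for a constant $c$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:good}, any large $n$ has a reflection $n^*\equiv n+2$ and a reflection $n^*\equiv n\pmod p$. Reflection changes parity. So finitely many reflections take $n$ to one of the indices $n(k)$. The first assertion now follows from Lemma~\ref{lem:seed} and Propositions~\ref{prop:neck} and~\ref{prop:wall}.

Over $U_n$, the parts of the spectral curve with $v(\lambda)\le\sigma_n$ and with $v(\lambda)<\sigma_n$ are therefore finite and flat. Call their degrees $\nu_n$ and $\nu'_n$. At the weight $(k,\chi)$, classical forms have slope at most $k-1$, and forms of smaller slope are classical \cite{Col}. Hence
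\[
\nu'_{n(k)}-O(1)\le\dim S_k(Np^2,\chi)\le\nu_{n(k)}\le\nu'_{n(k+p-1)}.
\]
The dimension is linear in $k$ up to a bounded error, and $\nu_n$ is nondecreasing. The estimate follows.
\end{proof}

Fix $e\ge1$, and let $n$ be large in terms of $e$. The \emph{sheet} $\cS_n$ is the part of $E$ over $U_n\cap U_{n+e}$ where
\[
\sigma_n(w)<v(\lambda)<\sigma_{n+e}(w).
\]
By Proposition~\ref{prop:count} it is finite over $U_n\cap U_{n+e}$, and its degree is at most a constant $G$ independent of $n$.

Suppose that $(n,M)$ and $(n+e,M)$ are both good. Let $S,u$ belong to the first pair and $S',u'$ to the second, so that $u'=p^{S-S'}u$. The second differences of $y_j(L)$ are $O(L)$, so $0<S-S'=O(\log n)$. The \emph{neck} $\cN$ is the part of $E$ over the annulus $\cA=\{\ar s<S'\}$ where
\[
v(u)<0<v(u').
\]
It is finite over $\cA$, and on it
\begin{equation}\label{eq:x}
v(z-M)>L,\qquad v(z-M)=S'-\ar s+O(\log n)\quad\text{if }s\ne0.
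\end{equation}
Put $n'=n^*-e$. The next lemma says that $\cN$ joins $\cS_n$ to $\cS_{n'}$.

\begin{lem}\label{lem:join}
Let $A=\{x_1\le v(z-M)\le x_2\}$, where $x_1,x_2$ are rational, $x_1\ge(\log n)^2$ and $2x_1\le x_2\le\theta/4$. Let $\cS$ be $\cS_n$ or $\cS_{n'}$. Let $\lambda_0$ be a $\mathbb{C}_p$-point of $\cA$ with $S'-\ar s=(x_1+x_2)/2$, and with $s<0$ or $s>0$ respectively.
\begin{enumerate}
\item The annulus $A$ lies in the base of $\cS$. We have $\cS|_A\subset\cN$, and $\cS|_A$ contains the fiber of $\cN$ over $\lambda_0$.
\item Let $Z$ be a union of components of $\cS|_A$, of degree $g$ over $A$. Then the norm of $\lambda$ from $Z$ to $A$ is a unit of degree $g$ or $-g$ respectively, and $\lambda-\lambda_0$ has exactly $g$ zeros on $Z$, counted with multiplicity.
\end{enumerate}
In particular $\cN$ has degree at most $G$ over $\cA$.
\end{lem}

\begin{proof}
We treat $\cS_n$; the other case is symmetric. Goodness gives $A\subset U_n\cap U_{n+e}$. On $\cS_n|_A$ we have
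\[
s=-S'+v(z-M)+O(\log n),
\]
so $-S'<s<0$. By \eqref{eq:overlap}, the inequalities defining $\cS_n$ and $\cN$ agree when $s<0$ and $v(z-M)>L$. Together with \eqref{eq:x}, this proves Part 1.

The norm of $\lambda/(z-M)$ is a unit on $A$ whose valuation varies by $O(\log n)$. The length of $A$ is at least $(\log n)^2$, so this unit has degree zero. The norm of $\lambda-\lambda_0$ has the same absolute value as the norm of $\lambda$ near the end $x_1$, and has constant absolute value near the end $x_2$. So it has $g$ zeros.
\end{proof}

\section{Components and degenerations}\label{sec:apps}

\subsection{Irreducible components over a small disc}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Over a closed disc, an irreducible component of the eigencurve surjects onto a Fredholm hypersurface. It therefore omits only finitely many weights (\cite{CM}). So we may shrink $\Omega$ and assume that $\Omega=\{v(z-z_0)\ge\mu\}$, with $z_0\in\Z_p$ and $\mu\ge1$ an integer. We must bound the number of connected components of $E|_\Omega$.

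Let $e=2p^\mu$, and let $\mathcal{P}$ be the set of sufficiently large $n\equiv z_0+\half\pmod{p^\mu}$. Call $z\in\Omega$ general if $v(z-M)\le\mu$ for all integers $M$. Since $0$ is regular, a general point lies in $U_n$ for every $n\in\mathcal{P}$. In particular $\Omega\cap U_n\cap U_{n+e}$ is nonempty and connected.

Say that a component $Z$ of $E|_\Omega$ \emph{occupies} $n\in\mathcal{P}$ if it meets $\cS_n$. It then contains a connected component of $\cS_n|_\Omega$. So at most $G$ components occupy any given $n$.

Over a general point, the sheets $\cS_n$ with $n\in\mathcal{P}$ contain all but at most $\nu_{\min\mathcal{P}}$ points of $E$. Any finite set of components has points over a common general weight. So at most $\nu_{\min\mathcal{P}}$ components occupy no index.

Now suppose $Z$ occupies $n$. By Lemma~\ref{lem:good}, there are at least $n/(6p^\mu)$ integers $M\in\Omega\cap[1.5n,1.9n]$ for which $(n,M)$ and $(n+e,M)$ are both good. For each of them the neck lies over $\Omega$. By Lemma~\ref{lem:join}, $Z$ contains a component of the neck, and hence occupies
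\[
n'=2M+1-n-e\in\mathcal{P}\cap[1.5n,3n].
\]

Iterating, we find that for every large $J$ the component $Z$ occupies some index in $(J/9,J/3]$. It therefore occupies at least $J/(54p^\mu)$ indices up to $J$. But $\mathcal{P}$ has at most $J/p^\mu+1$ elements up to $J$. So at most $54G$ components occupy an index.
\end{proof}

\subsection{Choosing a chain}\label{sec:chain}

Let $f$ be as in Theorem~\ref{thm:main}, and let $W$ be the component containing its weight. This weight has coordinate $z_0=(k-k_*)/(p-1)$. It is a rational number in $\Z_p$. It is not an integer, because the nebentypus is nontrivial.

Call $j$ \emph{admissible} if $z_0-j+\half$ is regular. Then $z_0\in U_j$.

\begin{lem}\label{lem:adm}
There is a constant $C$, depending only on $p$, such that any $C\log k$ consecutive integers in $[1,2k]$ include an admissible one. For $1\le j\le2k$ we have $\sigma_j(z_0)=\frac{p-1}2j+O(\log k)$.
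\end{lem}

\begin{proof}
We have $x_M=v(z_0-M)=O(\log(k+\ar M))$. An integer $M$ obstructs $j$ only if $\ar{M-j+\half}\le2x_M$, and this happens for $4x_M$ values of $j$. Only those $M$ within $O(\log k)$ of our interval can obstruct its members. By \eqref{eq:sum}, an interval of length $\ell$ therefore has at most $4\ell/(p-1)+O(\log k)$ inadmissible members. This proves the first claim.

The sum of $1+x_M$ over an interval of $\ell$ integers of size $O(k)$ is $\frac p{p-1}\ell+O(\log k)$. The second claim now follows from \eqref{eq:R}.
\end{proof}

For a suitable $C_0$ we can thus choose admissible $j_1<j_2$ with
\[
0\le\sigma_{j_1}(z_0)<v(a_p(f))<\sigma_{j_2}(z_0)<k-1.
\]
Lemma~\ref{lem:adm} and Proposition~\ref{prop:count} also show that only $O(\log k)$ forms of weight $z_0$ have slope below $C_0\log k$. By Atkin-Lehner symmetry, only $O(\log k)$ classical ones have slope above $k-1-C_0\log k$. This justifies the comment after Theorem~\ref{thm:main}.

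Put $e=j_2-j_1$. From now on, constants may depend on $f$. For each large $i$ choose an integer $n_i\in[2^i,\,1.1\cdot2^i]$ such that
\[
\begin{array}{lll}
n_i\equiv j_1\pmod2,&\quad|n_i-j_1|=O(1/n_i)&\quad(i\text{ odd}),\\[2pt]
n_i\equiv j_2+1\pmod2,&\quad|n_i-(2z_0+1-j_2)|=O(1/n_i)&\quad(i\text{ even}).
\end{array}
\]
This is one congruence modulo $2p^\mu$, where $\mu$ is maximal with $2p^\mu\le2^i/10$. Define the integers
\[
M_i=\half(n_i+n_{i+1}+e-1),\qquad M_i^\circ=\half(n_i+j_2-1)\quad(i\text{ even}).
\]
Then $n_{i+1}=2M_i+1-n_i-e$. Both $|M_i-z_0|$ and $|M^\circ_i-z_0|$ are $O(1/n_i)$.

Let $n$ be $n_i$ or $n_i+e$. Then $z_0-n+\half$ is within $O(1/n)$ of one of the four numbers $\pm(z_0-j_1+\half)$, $\pm(z_0-j_2+\half)$. Call it $\theta_\infty$. It is regular and rational, and it is not in $\half+\Z$. So $|\theta_\infty-r|\ge c/\ar r$ for all $r\in\half+\Z$, with $c>0$. For an integer $M$ and $r=M-n+\half$, we deduce that for suitable constants $C,c>0$,
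\begin{equation}\label{eq:dioph}
\begin{aligned}
|z_0-M|>C/n&\ \Longrightarrow\ v(z_0-M)<\half\ar r\ \text{ and }\ |z_0-M|\ge c/\ar r,\\
|z_0-M|\le C/n&\ \Longrightarrow\ \ar r\ge cn.
\end{aligned}
\end{equation}
It follows that $(n,M_i)$ is good. Indeed, in the first case $v(M_i-M)=v(z_0-M)$. In the second, $v(M_i-M)=O(\log\ar r)$ if $M\ne M_i$.

So there is a neck $\cN_i\to\cA_i=\{\ar s<S'_i\}$ joining $\cS_{n_i}$ to $\cS_{n_{i+1}}$. We now shrink the bases. Choose $\epsilon_i\in p^\Z$ with $\epsilon_i\asymp n_i^{-1/2}$, and let $X_i=\lfloor n_i^{1/3}\rfloor$. Let $J_i$ be the set of $M\in I_{n_i}\cup I_{n_i+e}$ with $|M-z_0|\le\epsilon_i$. Put
\begin{align*}
B_i&=\{|z-z_0|\le\epsilon_i\}\setminus\bigcup_{M\in J_i}\{v(z-M)>X_i\},\\
B'_i&=\{\ar s\le S'_i-X_i/8\}\subset\cA_i.
\end{align*}
By \eqref{eq:dioph}, $\ar r\gg n_i^{1/2}$ for $M\in J_i$, and so $B_i\subset U_{n_i}\cap U_{n_i+e}$. The removed discs are disjoint, and $M_{i-1},M_i\in J_i$. For even $i$ the integer $M_i^\circ=n_i/2+O(1)$ is too small to lie in $J_i$, so $M_i^\circ\in B_i$.

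We call the spaces
\[
\dots,\quad\cS_{n_i}|_{B_i},\quad\cN_i|_{B'_i},\quad\cS_{n_{i+1}}|_{B_{i+1}},\quad\dots
\]
the \emph{links} of the chain. Apply Lemma~\ref{lem:join} to the annulus
\[
A_i=\{X_i/4\le v(z-M_i)\le X_i\}\subset B_i\cap B_{i+1}.
\]
Together with \eqref{eq:x}, it shows that every connected component of a link meets both neighboring links.

\subsection{Hecke eigenvalues along the chain}

\begin{lem}\label{lem:osc}
There are numbers $\delta_i\to0$ such that every analytic function on $E$ bounded by $1$ varies by at most $\delta_i$ on each connected component of $\cS_{n_i}|_{B_i}$ and of $\cN_i|_{B'_i}$.
\end{lem}

\begin{proof}
First let $\psi$ be a function bounded by $1$ on the base $\cA_i$. Its Laurent expansion shows that it varies by at most $p^{-X_i/8}$ on $B'_i$.

Next let $\psi$ be bounded by $1$ on $U_{n_i}\cap U_{n_i+e}$. Over $|z|\le1$ it has a Mittag-Leffler decomposition $\psi_0+\sum_H\psi_H$, in which every term is bounded by $1$. Here $\psi_0$ is analytic on the whole disc, and $\psi_H$ is the principal part at the hole $H$. On $B_i$ the term $\psi_0$ varies by at most $\epsilon_i$. A hole has center $M$ and radius $p^{-\ar r/2}$, with $r$ as in \eqref{eq:dioph}. For $z,z'\in B_i$ we get
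\[
|\psi_H(z)-\psi_H(z')|\le\frac{p^{-\ar r/2}\,\epsilon_i}{|z-M|\,|z'-M|}.
\]
If $M\notin J_i$, the denominator is at least $(c/\ar r)^2$. If $M\in J_i$, it is at least $p^{-2X_i}$, while $\ar r\gg n_i^{1/2}$. In both cases the bound is $O(\epsilon_i)$.

Finally, let $T$ be bounded by $1$ on $E$. Apply these estimates to the coefficients of its characteristic polynomial on a sheet or a neck. Let $P_0$ be the value of this polynomial at one point of $B_i$ or $B'_i$. It is monic of degree at most $G$, and $|P_0(T)|=O(\epsilon_i)$ on the link. So $T$ takes values in finitely many discs of radius $O(\epsilon_i^{1/G})$. On a connected component it takes values in just one of them.
\end{proof}

\begin{prop}\label{prop:section}
For large $i$, the links have sections over $B_i$ and $B'_i$ with the following properties. Over $A_i$, the images of the sections over $B_i$ and $B_{i+1}$ lie in the image of the section over $B'_i$. As $i\to\infty$, the $q$-expansions on the sections converge uniformly to $\sum_{p\nmid n}a_n(f)q^n$.
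\end{prop}

\begin{proof}
For a weight $z$, let $V_z$ be the space of cuspidal overconvergent forms of slope strictly between $\sigma_{j_1}(z_0)$ and $\sigma_{j_2}(z_0)$. Over a small disc around $z_0$, these spaces form a vector bundle with a Hecke action. The space $V_{z_0}$ consists of classical cusp forms of level $Np$. By multiplicity one, there is an integral combination $T$ of the operators $T_\ell$, $\ell\nmid Np$, whose eigenvalue $\tau$ on $f$ is a simple root of its characteristic polynomial $P$ on $V_{z_0}$. For $z$ near $z_0$, the root near $\tau$ belongs to a unique normalized eigenform $f^{(z)}\in V_z$, and $f^{(z)}\to f$ as $z\to z_0$.

Let $i$ be even and $M=M_i^\circ$. Then $n_i=2M+1-j_2$ and $n_i+e=2M+1-j_1$. By Theorem~\ref{thm:ghost}(4), the fiber of $\cS_{n_i}$ over $M$ consists of the eigenforms with
\[
\sigma_{j_1}(z_0)<k(M)-1-v(\lambda)<\sigma_{j_2}(z_0).
\]
Forms with these slopes are classical and $p$-old. Exchanging the two $p$-stabilizations identifies the space they span with $V_M$, compatibly with the Hecke operators away from $p$.

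So on this fiber the values of $T$ approach the roots of $P$. Exactly one point has $T$ close to $\tau$, namely the other stabilization $f_i^*$ of $f^{(M)}$. The eigencurve is \'etale over weight space at $f^*_i$, since the root is simple. We have $a_n(f_i^*)\to a_n(f)$ for $p\nmid n$, and $a_n(f^*_i)\to0$ for $p\mid n$.

Fix $\varepsilon>0$ smaller than the distance between any two distinct roots of $P$, and start the chain at a large even index. Each component of a link meets the previous link. By Lemma~\ref{lem:osc} and the ultrametric inequality, every value of $T$ on every link is within $\varepsilon$ of a root of $P$. Hence the locus $|T-\tau|\le\varepsilon$ is open and closed in each link.

On the first link this locus has degree one. By Lemma~\ref{lem:join} it has degree one on every link. This gives the sections and their compatibility.

Consecutive sections meet, and every $a_n$ varies by at most $\delta_i$ on the $i$-th ones. So the $q$-expansions converge uniformly. The sections contain the points $f_i^*$, which identifies the limit.
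\end{proof}

\subsection{Uniformizing the chain}

It remains to recognize the union of the sections as a perforated disc. We need the following standard fact.

\begin{lem}\label{lem:unif}
Let $C_1,C_2,\dots$ be oriented open annuli, each with two disjoint open subannuli at its ends. Glue the final end of $C_i$ to the initial end of $C_{i+1}$, preserving orientations. If the total length is infinite, the result is a punctured open disc in which the $C_i$ are concentric annuli.
\end{lem}

\begin{proof}
Fill in the initial end of $C_1$ to get an open disc $\Delta_1$. Suppose that $\Delta_i=\Delta_1\cup C_2\cup\dots\cup C_i$ is an open disc. Capping off the final end of $\Delta_i\cup C_{i+1}$ gives a smooth proper curve covered by two discs that meet in an annulus. This curve is $\mathbb{P}^1$, so $\Delta_{i+1}$ is again an open disc.

Choose coordinates $\zeta_i$ on the $\Delta_i$ that vanish at one point of $\Delta_1\setminus C_1$ and have the same derivative there. Their radii $\varrho_i$ tend to infinity. Injectivity gives $\zeta_{i+1}=\zeta_i+\sum_{j\ge2}c_j\zeta_i^j$ with $|c_j|\le\varrho_i^{1-j}$. So the $\zeta_i$ converge to an isomorphism $\bigcup\Delta_i\to\mathbb{A}^1$. Its reciprocal is the required coordinate.
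\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A_i^\circ\subset A_i$ be the annulus $0.4X_i<v(z-M_i)<0.6X_i$. By Lemma~\ref{lem:join}, on the sections over $B_i$ and $B_{i+1}$ the function $\lambda$ has degrees $1$ and $-1$ on $A_i^\circ$. It therefore maps the two copies of $A_i^\circ$ isomorphically onto concentric subannuli of $B'_i$, one in $s<0$ and one in $s>0$. Let $H'_i\subset B'_i$ be the open annulus that has these as its ends.

Also let
\[
H_i=\{z\in\mathbb{P}^1:\ v(z-M_{i-1})<0.6X_{i-1},\ \ v(z-M_i)<0.6X_i\}.
\]
This is an open annulus with coordinate $\zeta=(z-M_i)/(z-M_{i-1})$ and with ends $A^\circ_{i-1}$ and $A^\circ_i$.

Starting from a large index $i_0$, glue $H'_{i_0},H_{i_0+1},H'_{i_0+1},\dots$ along these ends. By Lemma~\ref{lem:unif} the result is a punctured open disc. Cut it along a circle in $H'_{i_0}$ and rescale, to obtain $D^\times$ with a coordinate $t$.

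The sections of Proposition~\ref{prop:section} agree on overlaps. They define an analytic map to $E$, and hence to $\esc$, on the complement in $D^\times$ of the sets $H_i\setminus B_i$. As $t\to0$ the weight tends to $z_0$, and the $q$-expansion has the stated limit.

Each $H_i\setminus B_i$ is a finite disjoint union of open discs. For a disc in an annulus, call the ratio of its radius to the absolute value of its center its relative radius. This is invariant under isomorphisms of annuli, so we may compute it using $\zeta$. The disc $|z-z_0|>\epsilon_i$ has relative radius
\[
|M_i-M_{i-1}|/\epsilon_i=O(n_i^{-1/2}).
\]
The disc around $M\in J_i\setminus\{M_{i-1},M_i\}$ has relative radius
\[
\frac{p^{-X_i}\,|M_i-M_{i-1}|}{|M-M_i|\,|M-M_{i-1}|}=O(n_i^2p^{-X_i}),
\]
which is smaller still.

Finally, $H_j$ and $H'_j$ have length $O(n_j)$, and the $n_j$ grow geometrically. So $v(t)=O(n_i)$ on $H_i$. Hence a removed disc with center $t_j$ has relative radius $O(v(t_j)^{-1/2})$, as required.
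\end{proof}

\addcontentsline{toc}{section}{References}

\begin{thebibliography}{99}

\bibitem{An} J. An, \emph{Slope distributions of $\mathcal{L}$-invariants for modular forms}, arXiv:2411.03278.

\bibitem{BP} J. Bergdall and R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, I and II, arXiv:1611.03804 and arXiv:1710.01572.

\bibitem{Buz} K. Buzzard, \emph{Eigenvarieties}, in $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem{BC} K. Buzzard and F. Calegari, \emph{The $2$-adic eigencurve is proper}, Doc. Math., Extra Volume (2006).

\bibitem{Cal} F. Calegari, \emph{The Coleman-Mazur eigencurve is proper at integral weights}, Algebra Number Theory 2 (2008).

\bibitem{Che} G. Chenevier, \emph{Sur la densit\'e des repr\'esentations cristallines du groupe de Galois absolu de $\Q_p$}, arXiv:1012.2852.

\bibitem{CGY} A. Chitrao, E. Ghate and S. Yasuda, \emph{Semi-stable representations as limits of crystalline representations}, arXiv:2109.13676.

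\bibitem{Col} R. Coleman, \emph{Classical and overconvergent modular forms of higher level}, J. Th\'eor. Nombres Bordeaux 9 (1997).

\bibitem{CM} R. Coleman and B. Mazur, \emph{The eigencurve}, in Galois representations in arithmetic algebraic geometry, London Math. Soc. Lecture Note Ser. 254, 1998.

\bibitem{CS} R. Coleman and W. Stein, \emph{Approximation of eigenforms of infinite slope by eigenforms of finite slope}, in Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem{Colmez} P. Colmez, \emph{Repr\'esentations triangulines de dimension $2$}, Ast\'erisque 319 (2008).

\bibitem{DL} H. Diao and R. Liu, \emph{The eigencurve is proper}, Duke Math. J. 165 (2016).

\bibitem{Hel} E. Hellmann, \emph{Families of $p$-adic Galois representations and $(\varphi,\Gamma)$-modules}, Comment. Math. Helv. 91 (2016).

\bibitem{Kis} M. Kisin, \emph{Overconvergent modular forms and the Fontaine-Mazur conjecture}, Invent. Math. 153 (2003).

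\bibitem{LTXZ1} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{A local analogue of the ghost conjecture of Bergdall-Pollack}, arXiv:2206.15372.

\bibitem{LTXZ2} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem{LWX} R. Liu, D. Wan and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).

\bibitem{Ye} L. Ye, \emph{A modular proof of the properness of the Coleman-Mazur eigencurve}, arXiv:2010.10705.

\end{thebibliography}

\end{document}
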